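\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathscr H}
\newcommand{\kq}{\mathfrak q}
\newcommand{\kQ}{\mathfrak Q}
\newcommand{\an}{\mathrm{an}}
\newcommand{\um}{\mathrm{um}}
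\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\RR}{\mathrm R}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{\'Etale cohomology of schemes over Banach rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the \'etale cohomology with torsion coefficients of a proper scheme over an arbitrary commutative Banach ring is that of its Berkovich analytification. This extends Benoist's comparison theorem from Stein compacta to bases that may mix archimedean and non-archimedean points. We deduce a comparison theorem for all schemes of finite type over the ring of power series in $n$ variables with integer coefficients that converge near a closed polydisc of radii $<1$. The fraction field of this ring is shown to have virtual cohomological dimension $n+2$, and Hilbert's 17th problem is solved in it with $2^{n+2}$ squares.
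\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Hilbert's 17th problem for arithmetic power series}

By theorems of Artin \cite{Artin} and Pfister \cite{Pfister}, a nonnegative real polynomial in $n$ variables is a sum of $2^n$ squares of rational functions. Benoist \cite[Theorem 7.4]{Stein} found an analytic counterpart. It applies, for instance, to a real power series that converges near a closed polydisc
$$D=\{z\in\CC^n\mid |z_i|\leq r_i\textrm{ for all }i\}$$
and is nonnegative near $D\cap\R^n$. Such a series is a sum of $2^n$ squares of quotients of real series converging near $D$.

Suppose now that the series has integer coefficients, and that we ask the same of the numerators and denominators. Fix $n\geq 1$ and radii $0<r_i<1$. Let $\cA\subset\Z[[T_1,\dots,T_n]]$ be the ring of series that converge in a neighborhood of $D$, and set $F:=\Frac(\cA)$. These rings were introduced by Harbater \cite{Harbater} for $n=1$, and studied by Lemanissier and Poineau \cite[\S 8.5]{LP} for all $n$.

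\begin{thm}[Theorem \ref{sos}]
\label{th1}
An element of $\cA$ is a sum of $2^{n+2}$ squares in $F$ if and only if it is nonnegative on a neighborhood of $D\cap\R^n$ in $\R^n$.
\end{thm}

We do not claim that the number $2^{n+2}$ is optimal.

\subsection{Cohomological dimension}

As in \cite{Stein}, the number of squares is controlled by Galois cohomology, through the Milnor conjectures \cite{Voevodsky}.

\begin{thm}[Theorem \ref{cd}]
\label{th2}
The field $F(\sqrt{-1})$ has cohomological dimension $n+2$.
\end{thm}

This is the same value as for $\Q(\sqrt{-1})(T_1,\dots,T_n)$, although $F$ has uncountable transcendence degree over $\Q$.

\subsection{Algebraic and analytic \'etale cohomology}

The source of Benoist's results is his comparison theorem \cite[Theorem 6.1]{Stein}. For a scheme of finite type over a Stein compactum, it identifies the \'etale cohomology of a torsion sheaf with the cohomology of its analytification, provided that the scheme is proper or the sheaf is constructible.

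Several related theorems have appeared since. Benoist has treated noncompact finite-dimensional Stein spaces, for constructible sheaves on proper schemes of finite presentation \cite[Theorem 1.1]{Steinalg}, and at the generic point in dimension $\leq 2$ \cite[Theorem 6.6]{Steinsurf}. Aoki \cite[\S 4]{Aoki} has treated constant coefficients on the spectrum of any commutative complex Banach algebra. In non-archimedean geometry, comparison theorems of this type go back to Berkovich \cite[\S 7]{Ber93}, Fujiwara \cite{Fujiwara} and Huber \cite[Chapter 3]{Huber}.

None of these results applies to $\cA$. This ring contains no field, and the analytic space attached to it has archimedean points, $p$-adic points, and points of characteristic $p$ for every $p$. Our main result places no restriction on the Banach ring that serves as a base.

If $X$ is a scheme over a commutative Banach ring $A$, its Berkovich analytification $X^{\an}$ consists of the points of $X$ equipped with an absolute value that is bounded by the norm on $A$. Each $x\in X^{\an}$ has a completed residue field $\sH(x)$. The \'etale site of $X^{\an}$ is formed by the open subsets of the analytifications of \'etale $X$-schemes (see \S\ref{parsite}).

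\begin{thm}[Theorem \ref{main}]
\label{th3}
Let $A$ be a commutative Banach ring, let $X$ be a proper $A$-scheme, and let $\LL$ be a torsion abelian \'etale sheaf on $X$. Then the morphisms
$$H^k_{\et}(X,\LL)\to H^k_{\et}(X^{\an},\LL^{\an})$$
are bijective for all $k\geq0$. In particular, there is a spectral sequence
$$E_2^{p,q}=H^p(X^{\an},\cL^q)\implies H^{p+q}_{\et}(X,\LL),$$
where $\cL^q$ is a sheaf on the compact space $X^{\an}$ whose stalk at $x$ is the Galois cohomology group $H^q(\sH(x),\LL)$.
\end{thm}

The ring $A$ need not be noetherian, uniform or sheafy. The sheaf $\LL$ need not be constructible, and its torsion need not be invertible in $A$. The last two points are essential for Theorem \ref{th2}.

Over $\CC$, the sheaves $\cL^q$ vanish for $q>0$. Theorem \ref{th3} then contains Aoki's result and the proper case of the theorem on Stein compacta, to which the constructible case is reduced in \cite{Stein} (see Remark \ref{rems} (i)). It does not contain the noncompact theorems of \cite{Steinalg,Steinsurf}, and we have nothing new to say about meromorphic function fields of noncompact Stein spaces.

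\subsection{Nonproper schemes}

Over a general Banach ring, properness cannot be dropped (Remark \ref{rems} (ii)). Over $\cA$, we can nevertheless deal with all schemes of finite type.

Let $\cA^h$ be the henselization of $\cA$ along the ideal $(T_1,\dots,T_n)$, and set $G:=\Gal(\CC/\R)$. An $\cA$-scheme of finite type $X$ defines a $G$-equivariant complex space over a neighborhood of $D$. For $K=D$ or $K=\{0\}$, we write $H^k_G(X|_K,\LL)$ for the colimit of its $G$-equivariant cohomology above smaller and smaller neighborhoods of $K$.

\begin{thm}[Theorem \ref{MV}]
\label{th4}
Let $\LL$ be a constructible torsion sheaf on an $\cA$-scheme of finite type $X$. There is a long exact sequence
$$\cdots\to H^k_{\et}(X,\LL)\to H^k_{\et}(X_{\cA^h},\LL)\oplus H^k_G(X|_D,\LL)\to H^k_G(X|_{\{0\}},\LL)\to\cdots.$$
\end{thm}

For \'etale cohomology, $\Spec(\cA)$ thus behaves as if it were obtained by attaching the polydisc $D$ to $\Spec(\Z)$ at the real place. This agrees with the picture of formal-analytic arithmetic surfaces developed by Bost and Charles \cite{BC}.

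\subsection{Proof of the comparison theorem}

The heart of the matter is a topological statement.

\begin{thm}[Theorem \ref{acyclic}]
\label{th5}
Let $R$ be an absolutely integrally closed domain with an arbitrary seminorm. Its Berkovich spectrum satisfies $H^k(\cM(R),\Z/m)=0$ for all $k,m\geq1$.
\end{thm}

We borrow from \cite[Proposition 3.4]{Stein} the idea of killing classes on finite coverings by a Mayer--Vietoris induction on the degree. There, the induction is driven by Grauert's bump method, which is not available to us. We use instead the Laurent coverings $\{|f|\leq r\}\cup\{|f|\geq r\}$ familiar from Tate's acyclicity theorem. The class of spaces in Theorem \ref{th5} is stable under these cuts, so everything reduces to degree $1$. That case is settled by Cartan's matrix lemma, used as in Harbater's patching method, and by Newton approximation in the manner of Elkik \cite{Elkik}.

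The passage from Theorem \ref{th5} to Theorem \ref{th3} is an effaceability argument, as in \cite{Gabber} and \cite{Steinalg}. In degree $0$, it uses Shilov's idempotent theorem for Banach rings \cite[Theorem 2.18]{Scholze}.

\subsection{Structure of the article}

Section \ref{secBerk} sets up the \'etale site of an analytification. Theorem \ref{th5} is proved in Section \ref{seckill}. It yields a relative comparison theorem in Section \ref{secrel}, and Theorem \ref{th3} in Section \ref{secabs}. Section \ref{secarith} contains the proofs of Theorems \ref{th2} and \ref{th4}, and Section \ref{secsos} that of Theorem \ref{th1}.

Rings are commutative and compact spaces are Hausdorff. References to \cite{Stein} follow the numbering of the published version.

\section{Berkovich spaces and their \'etale topology}
\label{secBerk}

This section fixes conventions, and expresses analytic \'etale cohomology in terms of sheaves on topological spaces.

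\subsection{Seminormed rings}
\label{parnorm}

A \emph{seminorm} on a ring $A$ is a map $\|\cdot\|:A\to\R_{\geq0}$ such that $\|0\|=0$, $\|1\|\leq1$, $\|a-b\|\leq\|a\|+\|b\|$ and $\|ab\|\leq\|a\|\|b\|$. A \emph{Banach ring} is a separated and complete seminormed ring. The \emph{spectrum} $\cM(A)$ is the set of nonzero multiplicative seminorms bounded by $\|\cdot\|$, with the topology of pointwise convergence. It is compact, and is unchanged by separated completion \cite[\S 1.2]{Ber90}.

We will use \emph{Shilov's theorem} in the form of \cite[Theorem 2.18]{Scholze}: the idempotents of a Banach ring $A$ correspond bijectively to the open and closed subsets of $\cM(A)$.

A finite free algebra $B$ over a Banach ring $A$ will be normed as follows. Fix a basis, form the matrix of multiplication by $b\in B$, and let $\|b\|$ be the largest sum of the norms of the entries of a row. This makes $B$ a Banach ring. If a multiplicative seminorm on $B$ induces a point of $\cM(A)$, then it is bounded by this norm, since the value of $b$ in its residue field is an eigenvalue of the matrix.

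\subsection{Analytification}

Let $A$ be a seminormed ring and let $X$ be an $A$-scheme. A point of $X^{\an}$ is a point of $X$ together with an absolute value on its residue field that induces a point of $\cM(A)$. Trivial absolute values are allowed. The completion of the residue field at $x\in X^{\an}$ is denoted by $\sH(x)$. We give $X^{\an}$ the coarsest topology for which $U^{\an}$ is open and $|g|$ is continuous on it, for all $U\subset X$ open and all $g\in\cO(U)$. Thus $\Spec(A)^{\an}=\cM(A)$.

\begin{lem}
\label{topology}
Let $X$ be a separated $A$-scheme of finite type, and let $f:Y\to X$ be such that $Y$ is integral over a proper $X$-scheme. Then $f^{\an}$ is a proper map of locally compact Hausdorff spaces. It is surjective if $f$ is.
\end{lem}

\begin{proof}
By Tychonoff's theorem, a set of multiplicative seminorms on a ring is relatively compact as soon as each element of the ring is bounded on it. It follows that $U^{\an}$ is locally compact for $U\subset X$ affine open. If $U'$ is another affine open subset, then $\cO(U\cap U')$ is generated by $\cO(U)$ and $\cO(U')$. So $(U\cap U')^{\an}\to U^{\an}\times U'^{\an}$ is proper, hence closed, and $X^{\an}$ is Hausdorff.

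The same criterion shows that $f^{\an}$ is proper if $f$ is integral, since the roots of a monic polynomial are bounded in terms of its coefficients. It also applies to $\PP^N_X\to X$, whose analytification is covered by $N+1$ relative closed unit polydiscs. The surjectivity assertion holds because absolute values extend to algebraic extensions. The general case follows from Chow's lemma \cite[Tag 0202]{SP}.
\end{proof}

\begin{lem}
\label{idempotents}
Let $B$ be a finite algebra over a Banach ring $A$. The idempotents of $B$ correspond bijectively to the open and closed subsets of $\Spec(B)^{\an}$.
\end{lem}

\begin{proof}
Write $B=B'/I$ with $B'$ finite free over $A$, and let $\bar I$ be the closure of $I$. The Banach ring $B'/\bar I$ has spectrum $\Spec(B)^{\an}$. By Shilov's theorem, we need only see that its idempotents lift uniquely to $B$.

An element of $\bar I$ is congruent modulo $I$ to elements of arbitrarily small norm. So $\bar I/I$ lies in the Jacobson radical of $B$, which gives uniqueness. Let $e\in B'$ be such that $e^2-e\in\bar I$, and choose $h\equiv e^2-e \pmod I$ of small norm. By the contraction principle, the equation $y+y^2=-h/(1+4h)$ has a small solution $y\in B'$, and $y\in hB'\subset\bar I$. Then $e':=e+(2e-1)y$ is congruent to $e$ modulo $\bar I$, and
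$$e'^2-e'=e^2-e+(2e-1)^2(y+y^2)\equiv h+(1+4h)(y+y^2)=0\pmod I.\qedhere$$
\end{proof}

\subsection{The \'etale site}
\label{parsite}

The objects of the site $X^{\an}_{\et}$ are the pairs $(U,V)$, where $U$ is an \'etale $X$-scheme and $V\subset U^{\an}$ is open. A morphism $(U',V')\to(U,V)$ is an $X$-morphism $U'\to U$ sending $V'$ into $V$. A family $(U_i,V_i)\to(U,V)$ is a covering if the images of the $V_i$ cover $V$.

A \emph{geometric point} $\bar x$ above $x\in X^{\an}$ is a separable closure $\kappa(\bar x)$ of the residue field, with an extension of the absolute value. Its neighborhoods are the pairs $(U,V)$ equipped with a lift $\Spec(\kappa(\bar x))\to U$ inducing a point of $V$. All the extensions of an absolute value to a separable closure are conjugate. It follows that coverings are stable under base change, and that $\bar x$ defines a point of the site. These points form a conservative family, by the definition of coverings.

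The functors $U\mapsto(U,U^{\an})$ and $V\mapsto(X,V)$ define morphisms of sites
$$\varepsilon:X^{\an}_{\et}\to X_{\et}\quad\textrm{and}\quad\nu:X^{\an}_{\et}\to X^{\an}.$$
We set $\LL^{\an}:=\varepsilon^*\LL$, so that $\LL^{\an}_{\bar x}=\LL_{\bar x}$. Pulling back by $\varepsilon$ gives the \emph{comparison morphisms}
\begin{equation}
\label{compa}
H^k_{\et}(X,\LL)\to H^k_{\et}(X^{\an},\LL^{\an}).
\end{equation}
These constructions are functorial in $X$ and in $A$. We often use the same letter for a sheaf and its pull-backs.

\subsection{Split schemes}
\label{parsplit}

We say that a scheme $Y$ is \emph{split} if its local rings are strictly henselian. An \'etale $Y$-scheme is then locally isomorphic to $Y$, so \'etale sheaves on $Y$ are the same as Zariski sheaves. If moreover $U\subset Y$ and $V\subset U^{\an}$ are open, then $(U,V)\to(Y,V)$ is a covering and a monomorphism. Hence $(\nu_*\cF)_y=\cF_{\bar y}$ for every sheaf $\cF$, and $\nu$ identifies sheaves on $Y^{\an}_{\et}$ with sheaves on the topological space $Y^{\an}$.

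A scheme that is integral or pro-\'etale over a split scheme is split. A domain is \emph{absolutely integrally closed} if it is normal and its fraction field is algebraically closed. Its spectrum is then split.

Given a ring $B$, write it as a quotient of a polynomial ring $P$ over $\Z$. Let $P^+$ be the integral closure of $P$ in an algebraic closure of $\Frac(P)$, and set
\begin{equation}
\label{Bplus}
B^+:=B\otimes_PP^+.
\end{equation}
Then $\Spec(B^+)\to\Spec(B)$ is integral and surjective, and $B^+$ is a quotient of the absolutely integrally closed domain $P^+$.

More generally, every quasi-compact separated scheme $X$ admits an integral surjection $Y\to X$ with $Y$ split. Indeed, cover $X$ by finitely many affine open subsets $U_i=\Spec(B_i)$. Let $Y_i$ be the normalization of $X$ in $\Spec(B_i^+)\sqcup(X\setminus U_i)$, and take for $Y$ the fiber product of the $Y_i$ over $X$.

\subsection{Base change and descent}

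In the next statement, the fiber $Y_{\bar x}$ is analytified over the valued field $\kappa(\bar x)$.

\begin{prop}
\label{bc}
Let $X$ be a separated $A$-scheme of finite type.
\begin{enumerate}[(i)]
\item Let $f:Y\to X$ be a morphism. Assume that $f$ is proper, or that $Y$ is split and integral over a proper $X$-scheme. For every abelian sheaf $\cF$ on $Y^{\an}_{\et}$ and every geometric point $\bar x$ of $X^{\an}$, one has
$$(\RR^qf^{\an}_*\cF)_{\bar x}=H^q_{\et}((Y_{\bar x})^{\an},\cF).$$
\item Let $Y\to X$ be an integral surjection with $Y$ split, and let $\pi_j:Y_j\to X$ be its $(j+1)$-fold fiber power. For every abelian sheaf $\cF$ on $X^{\an}_{\et}$, one has $\RR^q(\pi_j^{\an})_*\cF=0$ for $q>0$, and the following sequence is exact:
\begin{equation}
\label{Cech}
0\to\cF\to(\pi_0^{\an})_*\cF\to(\pi_1^{\an})_*\cF\to\cdots.
\end{equation}
\item If $X$ is proper over $A$, then $H^k_{\et}(X^{\an},-)$ commutes with filtered colimits.
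\end{enumerate}
\end{prop}

\begin{proof}
We first prove (i) when $Y$ is split. The stalk is a colimit over the neighborhoods $(U,V)$ of $\bar x$ with $U$ affine. As $Y\times_XU$ is split, its terms are the cohomology groups of the preimages of the $V$ in the topological spaces $(Y\times_XU)^{\an}$. By Lemma \ref{topology}, we may replace the $V$ with compact neighborhoods, whose preimages are compact. The inverse limit of these preimages is $(Y_{\bar x})^{\an}$, and $Y_{\bar x}$ is split. We conclude by the continuity of sheaf cohomology with respect to cofiltered limits of compact spaces.

In (ii), the fiber $Y_{\bar x}$ is a nonempty profinite set $\Sigma$ whose residue fields are purely inseparable over $\kappa(\bar x)$. So the analytic fiber of $\pi_j$ is $\Sigma^{j+1}$. By the first paragraph, the higher direct images vanish, and the stalk of (\ref{Cech}) is the augmented complex of locally constant maps $\Sigma^{j+1}\to\cF_{\bar x}$. Any point of $\Sigma$ gives a contracting homotopy.

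To prove (i) for $f$ proper, apply (ii) to $Y$ and to $Y_{\bar x}$. This reduces us to the split case. Finally, (ii) yields a spectral sequence $H^q(Y_j^{\an},\cF)\Rightarrow H^{j+q}_{\et}(X^{\an},\cF)$. Assertion (iii) follows, as the $Y_j^{\an}$ are compact when $X$ is proper.
\end{proof}

\begin{lem}
\label{stalks}
Let $\LL$ be an abelian \'etale sheaf on a separated $A$-scheme of finite type $X$. For $x\in X^{\an}$, the restriction map $(\RR^q\nu_*\LL^{\an})_x\to H^q(\sH(x),\LL)$ is bijective.
\end{lem}

\begin{proof}
Choose $Y$ as in Proposition \ref{bc} (ii). The map of topological spaces $Y_j^{\an}\to X^{\an}$ is proper. Its fiber at $x$ is the profinite set underlying $Z_j:=Y_j\times_X\Spec(\sH(x))$, by the classical description of the extensions of an absolute value. By (\ref{Cech}), the stalk of $\RR\nu_*\LL^{\an}$ at $x$ is therefore the complex of sections of $\LL$ on these fibers.

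The compositum of $\sH(x)$ and $\kappa(\bar x)$ is separably closed: this is Krasner's lemma, and is clear if the absolute value is archimedean or trivial. So the zero-dimensional schemes $Z_j$ are split, and have no higher \'etale cohomology. By descent along the integral surjection $Z_0\to\Spec(\sH(x))$, the complex $H^0(Z_\bullet,\LL)$ computes $H^*(\sH(x),\LL)$.
\end{proof}

\section{Killing cohomology classes on absolute integral closures}
\label{seckill}

This section is devoted to Theorem \ref{acyclic}. The lemmas of \S\ref{parLaurent} and \S\ref{parNewton} are needed for classes of degree $1$.

\subsection{Laurent coverings}
\label{parLaurent}

Let $R$ be a seminormed domain, and set $K:=\cM(R)$. Fix a nonzero $f\in R$ and a real number $r>0$. For $a\in R[1/f]$, define
$$\|a\|_0:=\inf\sum_i\|a_i\|r^i,$$
where the infimum is over all the finite expressions $a=\sum_{i\in\Z}a_if^i$ with $a_i\in R$. Allowing only indices $i\leq0$ defines a seminorm $\|\cdot\|_-$ on $R[1/f]$. Allowing only indices $i\geq0$ defines a seminorm $\|\cdot\|_+$ on $R$.

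Let $R_0$, $R_-$ and $R_+$ be the three separated completions. Their spectra are the subsets
$$K_0=\{|f|=r\},\quad K_-=\{|f|\geq r\}\quad\textrm{and}\quad K_+=\{|f|\leq r\}$$
of $K$. There are contracting morphisms $R_\pm\to R_0$. The fiber product $\widetilde R:=R_+\times_{R_0}R_-$ is a Banach ring for the maximum of the two norms.

\begin{lem}
\label{Cartan}
\begin{enumerate}[(i)]
\item Any $c\in R_0$ can be written $c_++c_-$, with $c_\pm\in R_\pm$ and $\|c_+\|_++\|c_-\|_-\leq2\|c\|_0$.
\item The image of $R$ in $\widetilde R$ is dense.
\item If $g\in\GL_N(R_0)$ is a product of elementary matrices, then $g=h_+h_-$ for some $h_\pm\in\GL_N(R_\pm)$.
\end{enumerate}
\end{lem}

\begin{proof}
By separating the indices $i\geq0$ from the others, we can write any $a\in R[1/f]$ with $\|a\|_0<\delta$ as
\begin{equation}
\label{splitting}
a=b_++b_-,\quad\textrm{with } b_+\in R,\ \ b_-\in R[1/f]\ \textrm{ and }\ \|b_+\|_++\|b_-\|_-<\delta.
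\end{equation}
To get (i), express $c$ as the sum of a rapidly convergent series of elements of $R[1/f]$, and split each term.

For (ii), approximate the two components of an element of $\widetilde R$ within $\delta/2$ by $a_+\in R$ and $a_-\in R[1/f]$. Apply (\ref{splitting}) to $a_+-a_-$. The element $a_+-b_+=a_-+b_-$ lies in $R$, and approximates both components within $3\delta/2$.

For (iii), approximate the entries of the elementary factors of $g$ by elements of $R[1/f]$. This gives $\gamma\in\GL_N(R_-)$ such that $g\gamma^{-1}$ is close to $1$. We may thus assume that $g=1+c$ with $\|c\|\leq1/8$, where the norm of a matrix is now the sum of the norms of its entries. Split $c=c_++c_-$ as in (i). Then
$$1+c=(1+c_+)(1+c')(1+c_-),\quad\textrm{where } c'=-(1+c_+)^{-1}c_+c_-(1+c_-)^{-1},$$
and $\|c'\|\leq4\|c\|^2\leq\|c\|/2$. Repeat the construction with $c'$, and so on. The products of the left and of the right factors converge to the required $h_+$ and $h_-$.
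\end{proof}

\subsection{Finite \'etale algebras}
\label{parNewton}

The next lemma is the only place in this section where absolute integral closedness is used.

\begin{lem}
\label{Newton}
Let $R$ be an absolutely integrally closed domain, and let $R\to B$ be a morphism with dense image to a Banach ring. Let $E$ be a finite free \'etale $B$-algebra. Then $\Spec(E)$ is a finite disjoint union of open subschemes, each of which has at most one $\sH(x)$-point above any $x\in\cM(B)$.
\end{lem}

\begin{proof}
Write $E=B[Y_1,\dots,Y_N]/(P_1,\dots,P_N)$, in such a way that the Jacobian matrix $J$ of $P=(P_i)$ at the tautological point $y\in E^N$ is invertible \cite[Tag 00U9]{SP}. Norm $E$ as in \S\ref{parnorm}, so that all $B$-algebra morphisms $E\to\sH(x)$ are contracting.

Let $\varphi,\psi:E\to\sH(x)$ be two of them, and set $\delta:=\max_i|\varphi(y_i)-\psi(y_i)|$. Expand the equation $P(\psi(y))=0$ around $\varphi(y)$, and multiply by $\varphi(J^{-1})$. If $\delta\leq1$, we get $\delta\leq C\delta^2$, where $C$ does not depend on $x$, $\varphi$ or $\psi$. There is therefore a constant $c>0$ such that $\delta<c$ implies $\varphi=\psi$.

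Choose $P'\in R[Y_1,\dots,Y_N]^N$ with the same monomials as $P$, and with coefficients close to those of $P$. The map $v\mapsto v-J^{-1}P'(v)$ is a contraction of a small closed ball of $E^N$ centered at $y$. If $P'$ is close enough to $P$, its fixed point $y'$ satisfies $P'(y')=0$ and $\|y_i'-y_i\|<c/2$, and the Jacobian determinant $\Delta$ of $P'$ is invertible at $y'$. So $y'$ defines an $R$-morphism
$$\Spec(E)\to Z:=\Spec\big(R[Y_1,\dots,Y_N,\Delta^{-1}]/(P')\big).$$

The affine scheme $Z$ is \'etale over the normal domain $R$, whose fraction field is algebraically closed. It is thus a finite disjoint union of open subschemes of $\Spec(R)$. Pull this partition back to $\Spec(E)$. If $\varphi$ and $\psi$ belong to the same part, then $\varphi(y')=\psi(y')$. Hence $\delta<c$ and $\varphi=\psi$.
\end{proof}

\subsection{Induction on the degree}

We can now prove Theorem \ref{th5}.

\begin{thm}
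\label{acyclic}
Let $R$ be a seminormed absolutely integrally closed domain. Then $H^k(\cM(R),\Z/m)=0$ for all $k,m\geq1$.
\end{thm}

\begin{proof}
\setcounter{Step}{0}
We argue by induction on $k$, for all $R$ at once. In the notation of \S\ref{parLaurent}, the spaces $K_+$, $K_-$ and $K_0$ are spectra of $R$ or of $R[1/f]$ for suitable seminorms. They are therefore of the same kind as $K=\cM(R)$.

\begin{Step}
It suffices to show that, for all $R$, $f$ and $r$, the following map is injective:
\begin{equation}
\label{res}
H^k(K,\Z/m)\to H^k(K_+,\Z/m)\oplus H^k(K_-,\Z/m).
\end{equation}
\end{Step}

Assume this, and let $\alpha\in H^k(K,\Z/m)$ be nonzero. It vanishes locally on $K$, which is a closed subset of $\prod_{f\in R}[0,\|f\|]$. By compactness, there are nonzero $f_1,\dots,f_l\in R$ and $\delta>0$ such that $\alpha$ vanishes on every subset of $K$ on which each $|f_i|$ varies by at most $\delta$. Cut $K$ successively along the loci $|f_i|=\delta,2\delta,\dots$, keeping each time a half on which $\alpha$ is nonzero. After finitely many cuts, we reach a contradiction.

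\begin{Step}
The map (\ref{res}) is injective if $k\geq2$.
\end{Step}

By the Mayer--Vietoris sequence of the closed covering $K=K_+\cup K_-$, its kernel is a quotient of $H^{k-1}(K_0,\Z/m)$. This group vanishes by induction.

\begin{Step}
The map (\ref{res}) is injective if $k=1$.
\end{Step}

Let $\cT\to K$ be a $\Z/m$-torsor that is trivial on $K_+$ and on $K_-$. It is obtained by gluing $K_+\times\Z/m$ and $K_-\times\Z/m$ by means of a locally constant map $\theta:K_0\to\Z/m$. By Shilov's theorem, the sets $\theta^{-1}(j)$ are given by orthogonal idempotents $e_j\in R_0$ with sum $1$. The gluing acts on functions through the matrix $\sum_je_j\sigma^j$, where $\sigma\in\GL_m(\Z)$ is a cyclic permutation matrix.

The gluing matrix of $\cT\sqcup\cT$ is thus $g:=\sum_je_j(\sigma^j\oplus\sigma^j)$. It is a product of elementary matrices, because $\sigma^j\oplus\sigma^j\in\mathrm{SL}_{2m}(\Z)$. Write $g=h_+h_-$ as in Lemma \ref{Cartan} (iii). Since $g$ is a ring automorphism of $R_0^{2m}$, the set
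$$E:=\{(u_+,u_-)\in R_+^{2m}\times R_-^{2m}\mid u_+=gu_-\textrm{ in }R_0^{2m}\}$$
is an $\widetilde R$-algebra. The map $v\mapsto(h_+v,h_-^{-1}v)$ is an isomorphism of modules $\widetilde R^{2m}\to E$. It follows that the projections induce isomorphisms of algebras $E\otimes_{\widetilde R}R_\pm\to R_\pm^{2m}$. The discriminant of $E$ is then invertible in $R_+$ and in $R_-$, hence in $\widetilde R$. So $E$ is finite free and \'etale over $\widetilde R$.

For $x\in K$, the $\widetilde R$-algebra morphisms $E\to\sH(x)$ are the points of $\cT\sqcup\cT$ above $x$. Moreover, the idempotents of $E$ define open and closed subsets of $\cT\sqcup\cT$. By Lemmas \ref{Cartan} (ii) and \ref{Newton}, the space $\cT$ is a finite union of open and closed subsets that inject into $K$. Their images are open and closed, and they cover $K$. Hence $\cT$ has a section.
\end{proof}

\section{A relative comparison theorem}
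\label{secrel}

We give in \S\ref{parcrit} a criterion for (\ref{compa}) to be bijective. We check it for the projective line in \S\ref{parline}, and deduce Theorem \ref{relative}. Throughout, $A$ is a seminormed ring.

\subsection{An effaceability criterion}
\label{parcrit}

We say that a proper $A$-scheme $X$ \emph{satisfies comparison} if (\ref{compa}) is bijective for all $k\geq0$ and all torsion sheaves $\LL$.

\begin{lem}
\label{criterion}
Let $X$ be a proper $A$-scheme. Assume that the following holds for every finite $X$-scheme $X'$.
\begin{enumerate}[(a)]
\item The open and closed subsets of $X'$ and of $X'^{\an}$ correspond bijectively.
\item There is an integral surjection $Y\to X'$ such that $Y$ is split and $H^k(Y^{\an},\Z/m)=0$ for all $k,m\geq1$.
\end{enumerate}
Then $X$ satisfies comparison.
\end{lem}

\begin{proof}
Both sides of (\ref{compa}) commute with filtered colimits (Proposition \ref{bc} (iii)). We may therefore work with sheaves of $\Z/m$-modules. Any such sheaf is a filtered colimit of constructible ones. A constructible one embeds, with constructible cokernel, in $\pi_*\Z/m$ for some finite morphism of finite presentation $\pi:X'\to X$ (see \cite[Tags 03SA, 09Z7 and 095R]{SP}).

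If $\pi$ is finite, or integral with split source, then Proposition \ref{bc} (i) shows on stalks that
\begin{equation}
\label{integral}
(\pi_*\Z/m)^{\an}=\RR\pi^{\an}_*\Z/m.
\end{equation}
In addition, $\nu_*\Z/m=\Z/m$ on $X'^{\an}$ by Lemma \ref{stalks}. By (a), the map (\ref{compa}) is thus bijective for $k=0$ and $\LL=\pi_*\Z/m$ with $\pi$ finite. By left exactness and passage to the colimit, it is bijective for $k=0$ and all $\LL$.

By dimension shifting, it remains to see that $H^k_{\et}(X^{\an},\LL^{\an})=0$ if $k\geq1$ and $\LL$ is injective. A class in this group comes from a morphism $\LL_0\to\LL$ with $\LL_0$ constructible. By (b) and (\ref{integral}), the sheaf $\LL_0$ embeds in a sheaf $\LL_1$ such that $H^k_{\et}(X^{\an},\LL_1^{\an})=0$: take the direct image of $\Z/m$ by $Y\to X'\to X$. As $\LL$ is injective, $\LL_0\to\LL$ factors through $\LL_1$, and the class vanishes.
\end{proof}

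\subsection{The projective line}
\label{parline}

The valued field in the next lemma need not be complete.

\begin{lem}
\label{line}
Over a separably closed valued field $\kappa$, the scheme $\PP^1_\kappa$ satisfies comparison.
\end{lem}

\begin{proof}
Let $\Omega$ be the completion of an algebraic closure $\bar\kappa$ of $\kappa$. The analytification of a proper $\kappa$-scheme is homeomorphic to that of its base change to $\Omega$, because $\bar\kappa$ is purely inseparable over $\kappa$ and dense in $\Omega$. We use two consequences of GAGA for a proper $\Omega$-scheme: it has the same connected components as its analytification, and the same finite \'etale coverings. They are classical if $\Omega=\CC$, and are proved in \cite[\S\S 3.4--3.5]{Ber90} otherwise. The first gives condition (a) of Lemma \ref{criterion}.

To check (b), we may assume that $X'$ is an integral curve, by treating the irreducible components separately (those of dimension $0$ are trivial). Let $Y$ be the normalization of $X'$ in an algebraic closure of its function field, and let $t$ be the coordinate of $\PP^1_\kappa$. Consider the compact subsets $\{|t|\leq1\}$, $\{|t|\geq1\}$ and $\{|t|=1\}$ of $Y^{\an}$. They are the spectra, for the supremum seminorms, of the absolute integral closures of $\kappa[t]$, $\kappa[t^{-1}]$ and $\kappa[t,t^{-1}]$. By Theorem \ref{acyclic} and Mayer--Vietoris, $H^k(Y^{\an},\Z/m)=0$ for $k\geq2$.

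The scheme $Y$ is a limit of smooth projective curves $C$ over $\bar\kappa$, so a $\Z/m$-torsor on $Y^{\an}$ comes from some $C^{\an}$. By GAGA, it is the analytification of a finite \'etale covering of $C_\Omega$. This covering is defined over $\bar\kappa$ by \cite[X, Corollaire 1.8]{SGA1}, and therefore has a section over $Y$. Thus $H^1(Y^{\an},\Z/m)=0$.
\end{proof}

\subsection{Proper morphisms}

We conclude by the d\'evissage that is customary for proper base change theorems.

\begin{thm}
\label{relative}
Let $f:X\to S$ be a proper morphism of separated $A$-schemes of finite type, and let $\LL$ be a torsion sheaf on $X_{\et}$. Then $(\RR^qf_*\LL)^{\an}\to\RR^qf^{\an}_*\LL^{\an}$ is an isomorphism for all $q\geq0$.
\end{thm}

\begin{proof}
Call $f$ \emph{good} if the conclusion holds for all $\LL$. Good morphisms are stable under composition. By proper base change \cite[Tag 095T]{SP} and Proposition \ref{bc} (i), a morphism is good if its fibers at the geometric points of $S^{\an}$ satisfy comparison. So finite morphisms are good, and so are the projections $\PP^1_S\to S$, by Lemma \ref{line}.

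It remains to show that a proper scheme $X$ over a separably closed valued field $\kappa$ satisfies comparison. Use Chow's lemma and the finite surjection $(\PP^1)^N\to\PP^N$ to find a proper surjection $g:X'\to X$ with $X'$ finite over $(\PP^1_\kappa)^N$. Then $X'$ is also finite over $(\PP^1_X)^N$. Hence both $g$ and $X'\to\Spec(\kappa)$ are good.

Let $\mathbb I$ be an injective sheaf of $\Z/m$-modules on $X$, and embed $g^*\mathbb I$ in an injective sheaf $\mathbb J$. Then $\mathbb I$ is a direct factor of $g_*\mathbb J=\RR g_*\mathbb J$. By the previous paragraph, (\ref{compa}) is bijective for $g_*\mathbb J$, hence for $\mathbb I$. The general case follows by taking injective resolutions and filtered colimits.
\end{proof}

\section{An absolute comparison theorem}
\label{secabs}

We now assume that the base is complete, and prove the main theorem.

\begin{thm}
\label{main}
Let $A$ be a Banach ring, let $X$ be a proper $A$-scheme, and let $\LL$ be a torsion abelian sheaf on $X_{\et}$. Then
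$$H^k_{\et}(X,\LL)\to H^k_{\et}(X^{\an},\LL^{\an})=H^k(X^{\an},\RR\nu_*\LL^{\an})$$
is bijective for all $k\geq0$.
\end{thm}

\begin{proof}
By Theorem \ref{relative} and the Leray spectral sequences of $X\to\Spec(A)$, we may assume that $X=\Spec(A)$. We apply Lemma \ref{criterion}. Let $B$ be a finite $A$-algebra. Condition (a) is Lemma \ref{idempotents}.

For (b), take $Y=\Spec(B^+)$ as in (\ref{Bplus}). The space $Y^{\an}$ is compact by Lemma \ref{topology}. Define a seminorm on the absolutely integrally closed domain $P^+$ by $\|b\|:=\sup_{Y^{\an}}|b|$. A point of $\cM(P^+)$ vanishes on the kernel of the surjection $P^+\to B^+$, and the seminorm that it induces on $A$ is bounded by the norm of $A$. So $\cM(P^+)=Y^{\an}$, and Theorem \ref{acyclic} applies.
\end{proof}

The spectral sequence of Theorem \ref{th3} is the Leray spectral sequence of $\nu$. The stalks of $\cL^q=\RR^q\nu_*\LL^{\an}$ are given by Lemma \ref{stalks}.

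\begin{rems}
\label{rems}
(i) Let $K$ be a Stein compact subset of a Stein space, which we may assume to be reduced and finite-dimensional. Let $U$ be a Stein open neighborhood of $K$, and let $N\subset U$ be an $\cO(U)$-convex compact neighborhood of $K$. The uniform closure $A_N$ of $\cO(U)$ on $N$ is a Banach algebra with spectrum $N$, and the direct systems $(A_N)$ and $(\cO(U))$ are cofinal in one another. All the completed residue fields are equal to $\CC$. Applying Theorem \ref{main} to the $A_N$ therefore gives the proper case of \cite[Theorem 6.1]{Stein}. The constructible case is reduced to it in the first step of the proof given there, by means of \cite[Theorem 4.9]{Stein}.

(ii) Properness cannot be omitted, even for constant coefficients. Let $A$ be the Banach algebra of the series $\sum a_kT^k\in\CC[[T]]$ with $\sum|a_k|/k!<\infty$. As $\|T^k\|^{1/k}\to0$, the element $T$ vanishes on $\cM(A)$. The nonempty scheme $\Spec(A[1/T])$ thus has empty analytification.
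\end{rems}

\section{Arithmetic polydiscs}
\label{secarith}

After some commutative algebra in \S\ref{parreg}, we prove Theorem \ref{th4} in \S\ref{parMV} and Theorem \ref{th2} in \S\ref{parcd}.

We keep the notation $D$, $\cA$, $\cA^h$, $F$ and $G$ of the introduction, and write $T=(T_1,\dots,T_n)$. Let $\cR$ and $\cR_0$ be the rings of real power series that converge near $D$ and near $0$ respectively. The ring $\cA$ is noetherian by \cite[\S 8.5]{LP}. So is $\cR$ by \cite{Frisch}, and its maximal ideals correspond to the points of $D/G$.

\subsection{Regularity}
\label{parreg}

The proof of the next lemma adapts the Jacobian criteria of \cite[\S 30]{Matsumura}.

\begin{lem}
\label{regular}
The morphisms $\cA\to\cR$ and $\cA\to\cR_0$ are regular. For every prime number $p$, the local ring $\cA_{(p,T)}$ is excellent and regular of dimension $n+1$.
\end{lem}

\begin{proof}
The $(T)$-adic completion of $\cA$ is $\Z[[T]]$. It follows that $\Z[[T]]$, $\Z_p[[T]]$ and $\R[[T]]$ are flat over $\cA$. As $r_i<1$, any series with coefficients in $[0,1)$ lies in $\cR$. The sequence
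$$0\to\cA\to\Z[[T]]\oplus\cR\to\R[[T]]\to0$$
is therefore exact, and $\cR$ is flat over $\cA$.

Let $C$ be the completion of $\cA_{(p,T)}$, of $\cR_0$, or of $\cR$ at a maximal ideal. It is a ring of power series in $n$ variables $T_i-z_i$ over $\Lambda=\Z_p$, $\R$ or $\CC$. It is flat over $\cA$, and the derivations $\partial_i=\partial/\partial T_i$ act compatibly on $\cA$ and on $C$. By \cite[Theorems 32.1 and 32.4]{Matsumura} and \cite[7.8.3]{EGA}, it suffices to prove that the fibers of $\cA\to C$ are geometrically regular. Nonempty fibers of characteristic $p$ only occur if $\Lambda=\Z_p$. They are trivial, because $\cA/p=\mathbb F_p[[T]]=C/p$.

Let $\kq\subset\cA$ be a prime of residue characteristic $0$ and of height $h$, whose fiber is nonempty. Let $\kQ\subset C$ be a minimal prime of this fiber. By flatness, $\kQ$ has height $h$ and $\cA_\kq$ is regular. Let $\rho$ be the rank modulo $\kq$ of the matrix $(\partial_ig)$, where $g$ runs through $\kq$.

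There are $n-\rho$ derivations $\sum b_i\partial_i$ with $b_i\in\cA$ that preserve $\kq$ and whose coefficient vectors are linearly independent modulo $\kq$. They preserve $\kq C_\kQ$, hence also its radical because $\Q\subset C_\kQ$. They thus induce linearly independent continuous $\Lambda$-derivations of $C/\kQ$. This domain has characteristic $0$, and is finite over a ring of power series in $n-h$ variables over $\Lambda$. Such a derivation is determined by its values on these variables, so $n-\rho\leq n-h$.

We can therefore choose $g_1,\dots,g_h\in\kq$ with a Jacobian minor of size $h$ outside $\kq$. These elements generate $\kq\cA_\kq$, and they are part of a regular system of parameters of $C$ at every prime above $\kq$. The fiber is thus regular, and it is geometrically regular since the characteristic is $0$.
\end{proof}

\subsection{A Mayer--Vietoris sequence}
\label{parMV}

We view $\Z$ and $\R$ as $\cA$-algebras by setting $T=0$.

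\begin{prop}
\label{square}
Let $\cG$ be a bounded below complex on $\Spec(\cA)_{\et}$ with torsion cohomology sheaves. The restriction maps give rise to a distinguished triangle
$$\RG_{\et}(\cA,\cG)\to\RG_{\et}(\Z,\cG)\oplus\RG_{\et}(\cR,\cG)\to\RG_{\et}(\R,\cG)\to.$$
\end{prop}

\begin{proof}
\setcounter{Step}{0}
For $r_i<s_i<1$, let $B_s$ be the Banach ring of the real series $\sum a_IT^I$ with $\sum|a_I|s^I<\infty$, and set $A_s:=B_s\cap\Z[[T]]$. Then $\cA$ and $\cR$ are the filtered unions of the $A_s$ and of the $B_s$. By truncation and passage to the limit, it is enough to prove the statement with $A_s$ and $B_s$ in place of $\cA$ and $\cR$, for a constructible sheaf $\cG$ on $\Spec(A_s)$.

\begin{Step}
Translation to the Berkovich spectrum.
\end{Step}

As $\Z[T]$ is dense in $A_s$, the space $K:=\cM(A_s)$ consists of the multiplicative seminorms on $\Z[T]$ with $|T_i|\leq s_i$. Set $\cL:=\RR\nu_*\cG^{\an}$. Endow $\Z$ and $\R$ with the usual absolute value. Then $\cM(\Z)$ and $\cM(B_s)=D_s/G$ are closed subsets of $K$, where $D_s$ is the closed polydisc of radii $s_i$. They meet in the point $\cM(\R)$.

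These inclusions preserve completed residue fields. By Theorem \ref{main} and Lemma \ref{stalks}, the four terms of the triangle are the cohomology of $\cL$ on $K$ and on these three subsets. In view of the Mayer--Vietoris triangle of $\cM(\Z)\cup\cM(B_s)$, we have to show that
$$\RG_c(W,\cL)=0,\quad\textrm{where } W:=K\setminus(\cM(\Z)\cup\cM(B_s)).$$
Let $K_{\um}:=\{|2|\leq1\}\subset K$ be the ultrametric locus. We treat separately the closed subset $W\cap K_{\um}$ of $W$ and its complement.

\begin{Step}
One has $\RG_c(W\cap K_{\um},\cL)=0$.
\end{Step}

Let $|\cdot|_0$ be the trivial absolute value of $\Z$. The space $K_{\um}$ is the spectrum of the Banach ring $\Z[[T]]$ with the norm $\sum|a_I|_0s^I$, and $K_{\um}\setminus W$ is the spectrum of $(\Z,|\cdot|_0)$. By Theorem \ref{main} and Lemma \ref{stalks} again, the restriction from the first to the second is identified with $\RG_{\et}(\Z[[T]],\cG)\to\RG_{\et}(\Z,\cG)$. This is an isomorphism, by Gabber's invariance of torsion \'etale cohomology for henselian pairs \cite{Gabber}.

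\begin{Step}
One has $\RG_c(W\setminus K_{\um},\cL)=0$.
\end{Step}

By Ostrowski's theorem, the points of $W\setminus K_{\um}$ are the seminorms $a\mapsto|a(z)|^t$, where $z\in D_s\setminus\{0\}$, $0<t<1$ and $|z_i|^t\leq s_i$ for all $i$. Consider the continuous map to $D_s/G$ that sends this point to the class of $z$. Since $z\neq0$, each nonempty fiber $I$ is a half-open interval $t_0\leq t<1$.

The cohomology sheaves of $\cL$ are constant on $I$. Indeed, by (\ref{Cech}), $\cL$ is the complex of the direct images of $\cG$ by the proper maps $Y_j^{\an}\to K$. Raising absolute values to powers identifies the preimage of $I$ in $Y_j^{\an}$ with the product of $I$ and of a fiber, compatibly with the projection to $Y_j$ and with the face maps. Finally, a constant sheaf on a half-open interval has no compactly supported cohomology. The Leray spectral sequence with compact supports concludes the proof.
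\end{proof}

\begin{thm}
\label{MV}
Let $\LL$ be a torsion sheaf on a quasi-compact and quasi-separated $\cA$-scheme $X$. There is a long exact sequence
\begin{equation}
\label{les}
\cdots\to H^k_{\et}(X,\LL)\to H^k_{\et}(X_{\cA^h},\LL)\oplus H^k_{\et}(X_{\cR},\LL)\to H^k_{\et}(X_{\cR_0},\LL)\to\cdots.
\end{equation}
If $X$ is of finite type and $\LL$ is constructible, then $H^k_{\et}(X_{\cR},\LL)=H^k_G(X|_D,\LL)$ and $H^k_{\et}(X_{\cR_0},\LL)=H^k_G(X|_{\{0\}},\LL)$.
\end{thm}

\begin{proof}
Apply Proposition \ref{square} to the derived direct image $\cG$ of $\LL$ on $\Spec(\cA)$. The formation of $\cG$ commutes with the ind-\'etale base changes to $\cA^h$ and to $\cA\otimes\Q$. It commutes with the further base changes from $\cA\otimes\Q$ to $\cR$ and to $\cR_0$, by Lemma \ref{regular}, Popescu's theorem and smooth base change \cite[Tags 07GC and 0F09]{SP}. As $\cA^h$ and $\cR_0$ are henselian along $(T)$, we get from \cite{Gabber} that
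\begin{equation}
\label{hensel}
H^k_{\et}(X_{\cA^h},\LL)=H^k_{\et}(\Z,\cG)\quad\textrm{and}\quad H^k_{\et}(X_{\cR_0},\LL)=H^k_{\et}(\R,\cG).
\end{equation}
This proves (\ref{les}). The last assertion is Benoist's $G$-equivariant comparison theorem \cite[Theorem 6.5]{Stein}, for the Stein compacta $D$ and $\{0\}$.
\end{proof}

\subsection{Cohomological dimension}
\label{parcd}

We need three facts to bound the terms of (\ref{les}). The first one is local.

\begin{thm}[Gabber, Gabber--Orgogozo]
\label{local}
Let $B$ be an excellent henselian local domain of characteristic $0$ with algebraically closed residue field. Then $\Frac(B)$ has cohomological dimension $\leq\dim(B)$.
\end{thm}

For primes invertible in $B$, this is \cite[XV, Corollaire 1.2.4]{ILO}. For the residue characteristic, it is a case of the main theorem of \cite{GO}.

\begin{lem}
\label{AV}
Set $S:=\Spec(\Z[\sqrt{-1}])$, and let $\cF$ denote a torsion \'etale sheaf.
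\begin{enumerate}[(i)]
\item For $k\geq4$, one has $H^k_{\et}(S,\cF)=0$, and $H^k_{\et}(\Z,\cF)\to H^k_{\et}(\R,\cF)$ is bijective.
\item For every prime number $q$, one has $H^3_{\et}(S[1/q],\cF)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\cF$ is constructible. Assertion (i) is part of Artin--Verdier duality \cite[II, \S 3]{Milne}. For (ii), extend $\cF$ to $S$. The group in question is the cokernel of $\bigoplus_{v|q}H^3_v(S,\cF)\to H^3_{\et}(S,\cF)$. By \cite[II, Theorems 1.8 and 3.1]{Milne}, this map is dual to the restriction of $\mathrm{Hom}(\cF,\mathbb G_m)$ from $S$ to its henselizations at the places $v|q$. This restriction is injective, as a morphism to $\mathbb G_m$ is determined by its generic stalk.
\end{proof}

\begin{lem}
\label{arch}
Let $f\in\cA$ be nonzero and nonnegative near $D\cap\R^n$, and set $X:=\Spec(F[x]/(x^2+f))$. Then $X_{\cR}$ and $X_{\cR_0}$ have cohomological dimension $\leq n$.
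\end{lem}

\begin{proof}
The scheme $X$ is the limit of the $\Spec(\cA[x,1/af]/(x^2+f))$ for nonzero $a\in\cA$. Over a small enough open polydisc containing $D$, each of these affine schemes has a complex analytification of dimension $n$ without $G$-fixed points. By \cite[Theorem 6.6]{Stein}, this implies that its base changes to $\cR$ and to $\cR_0$ have cohomological dimension $\leq n$. The bound passes to the limit.
\end{proof}

\begin{thm}
\label{cd}
The field $E:=F(\sqrt{-1})$ has cohomological dimension $n+2$.
\end{thm}

\begin{proof}
\setcounter{Step}{0}
The lexicographic order of vanishing in $T_1,\dots,T_n$ is a valuation of $E$ with value group $\Z^n$ and residue field $\Q(\sqrt{-1})$. Its henselization is algebraic over $E$ and has cohomological dimension $n+2$. This gives the lower bound.

For the upper bound, let $M$ be a Galois module over $E$ killed by some $m\geq1$. Let $\eta:\Spec(E)\to\Spec(\cA[\sqrt{-1}])$ be the generic point, and let $\cK$ be the restriction of $\RR\eta_*M$ to the closed subscheme $S=\{T=0\}$. By (\ref{les}), (\ref{hensel}) and Lemma \ref{arch} with $f=1$, one has $H^k(E,M)=H^k_{\et}(S,\cK)$ for $k\geq n+2$. We must show that this group vanishes for $k\geq n+3$.

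\begin{Step}
The group $H^k_{\et}(S,\cK)$ vanishes for $k>n+3$, and is a quotient of $H^3_{\et}(S,\cK^n)$ for $k=n+3$. Here $\cK^b$ denotes the $b$-th cohomology sheaf of $\cK$.
\end{Step}

The stalks of $\cK^b$ are Galois cohomology groups of the fraction fields of strict henselizations of $\cA[\sqrt{-1}]$. By Lemma \ref{regular}, these rings are excellent. They are regular, because $T$ is a regular sequence and $S$ is regular. Their dimension is $n$ at the generic point of $S$, and $n+1$ at its closed points.

By Theorem \ref{local}, one has $\cK^b=0$ for $b>n+1$, and $\cK^{n+1}$ is a direct sum of sheaves supported at closed points. The latter has no cohomology in degrees $>1$. The claim now follows from Lemma \ref{AV} (i) and the spectral sequence $H^a_{\et}(S,\cK^b)\Rightarrow H^{a+b}_{\et}(S,\cK)$.

\begin{Step}
One has $H^{n+3}_{\et}(S,\cK)=0$.
\end{Step}

Let $V$ be an affine \'etale $\cA[\sqrt{-1}]$-scheme, and let $u:U\to S$ be its restriction to $S$. A class $\xi\in H^n_{\et}(V,\RR\eta_*M)$ induces a morphism
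\begin{equation}
\label{xi}
u_!\Z/m\to\cK[n].
\end{equation}
As $V$ and $\xi$ vary, the images of the sheaves $u_!\Z/m$ generate $\cK^n$. The functor $H^3_{\et}(S,-)$ is right exact on torsion sheaves and commutes with direct sums. By Step 1, it therefore suffices to prove that (\ref{xi}) induces zero on $H^3_{\et}(S,-)$.

Choose a prime number $q$ such that $u$ is finite above a neighborhood of the places dividing $q$. Let $j:S[1/q]\to S$ and $j_V:V[1/q]\to V$ be the inclusions. Since $q$ is invertible in $E$, the morphism $\xi:\Z/m\to(\RR\eta_*M)|_V[n]$ factors through $\RR(j_V)_*\Z/m$. Now $V$ is an $S$-scheme, and $\Z/m\to\RR(j_V)_*\Z/m$ factors, via the base change morphism, through the pull-back of $\RR j_*\Z/m$ to $V$. Restricting to $U$, we see that (\ref{xi}) factors through
$$u_!u^*\RR j_*\Z/m=\RR j_*j^*u_!\Z/m.$$
This equality holds because $u$ is finite \'etale near $q$. The map on $H^3_{\et}(S,-)$ thus factors through $H^3_{\et}(S[1/q],u_!\Z/m)$, which vanishes by Lemma \ref{AV} (ii).
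\end{proof}

\section{Application to Hilbert's 17th problem}
\label{secsos}

We follow the method of \cite[\S 7]{Stein}, in which the absence of orderings is detected by the vanishing of cohomology in high degrees.

\begin{thm}
\label{sos}
For $f\in\cA$, the following assertions are equivalent.
\begin{enumerate}[(i)]
\item The function $f$ is nonnegative on a neighborhood of $D\cap\R^n$ in $\R^n$.
\item The element $f$ is a sum of squares in $F$.
\item The element $f$ is a sum of $2^{n+2}$ squares in $F$.
\end{enumerate}
\end{thm}

\begin{proof}
The real zeros of a nonzero denominator are nowhere dense, so (iii) implies (i).

Assume (i), with $f\neq0$, and set $X:=\Spec(F[x]/(x^2+f))$. Let $\cG$ be the derived direct image of $\Z/2$ from $X$ to $\Spec(\cA)$. Its restriction to $\Spec(\Z)$ is bounded, by Lemma \ref{regular} and Theorem \ref{local}. For $k\gg0$, we thus have
$$H^k_{\et}(X_{\cA^h},\Z/2)=H^k_{\et}(\Z,\cG)=H^k_{\et}(\R,\cG)=H^k_{\et}(X_{\cR_0},\Z/2),$$
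by (\ref{hensel}) and Lemma \ref{AV} (i). Lemma \ref{arch} and (\ref{les}) now show that $H^k_{\et}(X,\Z/2)=0$ for $k\gg0$.

If $f$ were negative for some ordering of $F$, then $X$ would have a point with values in a real closed field. All the powers of the class of $-1$ in $H^1_{\et}(X,\Z/2)$ would then be nonzero, a contradiction. So $f$ is totally positive, and (ii) follows from \cite{Artin}.

Finally, if $F(\sqrt{-1})$ has cohomological $2$-dimension $\leq d$, then every sum of squares in $F$ is a sum of $2^d$ squares. This consequence of the Milnor conjectures, valid for any field, is \cite[Proposition 7.3]{Stein}. By Theorem \ref{cd}, it applies with $d=n+2$, and (ii) implies (iii).
\end{proof}

\end{document}
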